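\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbf C}\newcommand{\bR}{\mathbf R}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\cC}{\mathcal C}\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}\newcommand{\cE}{\mathcal E}
\newcommand{\CM}{T_{\rm CM}}\newcommand{\Tres}{T_{\rm res}}
\DeclareMathOperator{\sdim}{sdim}\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
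\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Cone}{Cone}

\begin{document}
\title[Resonant states and analytic torsion]{Resonant states and complex valued analytic torsion on locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every flat vector bundle on a closed odd dimensional locally symmetric space, we prove that the Cappell--Miller torsion is, up to sign, the leading Laurent coefficient at zero of the Ruelle zeta function times the torsion of finite dimensional complexes of resonant states. We deduce the modified Fried conjecture of Bismut and Shen for geodesic flows of closed oriented odd dimensional hyperbolic manifolds, and for their Anosov deformations. The resonant factor cannot be omitted: some closed hyperbolic $3$-manifold has acyclic characters whose zeta function vanishes at zero.
\end{abstract}
\maketitle
\tableofcontents

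\section*{Introduction}

This article compares the analytic torsion with the Ruelle zeta function on a closed odd dimensional locally symmetric space, with no assumption on the flat vector bundle.

Fried \cite{F86} expressed the torsion of an acyclic unitary flat bundle on a hyperbolic manifold as the value at zero of the zeta function, and conjectured similar formulas for other flows \cite{F87}. Shen \cite{S18} settled the locally symmetric case, after work of Moscovici and Stanton \cite{MS}. For non unitary bundles, the natural invariant is the complex valued torsion of Cappell and Miller \cite{CM}. M\"uller \cite{M20} and Spilioti \cite{Sp} treated bundles close to an acyclic unitary one on hyperbolic manifolds, and Shen \cite{S20} extended their results to every rank. An equality of absolute values is also known for acyclic bundles coming from representations of the ambient Lie group \cite{S21}.

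\subsection{The torsion and the zeta function}
Let $G$ be a linear connected real reductive group with maximal compact subgroup $K$ and Cartan decomposition $\fg=\fp\oplus\fk$. Fix an invariant symmetric form $B$, positive on $\fp$ and negative on $\fk$, for which this splitting is orthogonal. Let $\Gamma\subset G$ be discrete and cocompact, possibly with torsion, and put $Z=\Gamma\backslash G/K$. Throughout, $m=\dim Z$ is odd. So is $\delta=\operatorname{rk}_\bC G-\operatorname{rk}_\bC K$.

Let $F$ be the flat bundle of a representation $\rho:\Gamma\to{\rm GL}_r(\bC)$. For $\operatorname{Re}\sigma\gg1$, its Ruelle zeta function is
\[
R_\rho(\sigma)=\exp\sum_{[g]}\frac{\chi_{\rm orb}(B_{[g]}/\mathbb S^1)}{m_{[g]}}\Tr[\rho(g)]\,e^{-\sigma l_{[g]}}.
\]
The sum is over the non elliptic conjugacy classes of $\Gamma$. Here $B_{[g]}$ is the space of closed geodesics in the class $[g]$, and $l_{[g]}$, $m_{[g]}$ are their length and generic multiplicity \cite[Sections 4 and 7]{S20}. Let $\Box$ be the flat Laplacian on $\Omega^\bullet(Z,F)$, let $\Omega_0^\bullet$ be its generalised kernel, and set
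\[
D_\rho=\prod_{i=1}^m{\det}^*\big(\Box|_{\Omega^i(Z,F)}\big)^{(-1)^ii}.
\]
We normalise the Cappell--Miller torsion $\CM(F)\in(\det H^\bullet(Z,F))^{-2}$ as in \cite{S20}, so that it equals $D_\rho$ when $\Box$ is invertible; see \eqref{CM}.

\subsection{The results of M\"uller and Shen}
By \cite[Theorems 0.1 and 0.2]{S20}, $R_\rho$ is meromorphic on $\bC$, and its leading Laurent coefficient at $0$ is
\begin{equation}\label{Shen}
R_\rho^*=C_\rho D_\rho,
\end{equation}
with an explicit constant $C_\rho$. If $\rho$ is close enough to an acyclic unitary representation, the same theorems give $R_\rho(0)=\CM(F)$.

For general $\rho$, formula \eqref{Shen} and its hyperbolic predecessor \cite[Theorem 1.1]{M20} do not determine $\CM(F)$ dynamically. They leave out $C_\rho$ and the torsion of $\Omega_0^\bullet$, both of which are defined through Laplacians.

\subsection{The main results}
In Sections \ref{S2} and \ref{S4}, we define the \emph{resonance torsion} $\Tres(F)\in(\det H^\bullet(Z,F))^{-2}$, up to sign. It is built from the generalised kernel of the generator of the geodesic flow acting on Jacquet modules, with the de Rham operator and the contraction by this generator. No Hodge star or regularised determinant enters. On a hyperbolic manifold, it is the inverse of the torsion of the complex of Pollicott--Ruelle resonant states at zero (Proposition \ref{PR}).

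\begin{thm}\label{T1}
For every representation $\rho:\Gamma\to{\rm GL}_r(\bC)$, acyclic or not,
\begin{equation}\label{main}
R_\rho^*\,\Tres(F)=\pm\,\CM(F).
\end{equation}
\end{thm}

In the range considered in \cite{S20}, the complexes which define $\Tres(F)$ vanish, and $\Tres(F)=1$. One might hope that $R_\rho(0)=\CM(F)$ for all acyclic $\rho$, or at least on a connected component of acyclic representations which contains a unitary one. This is false.

\begin{thm}\label{T2}
There are a closed oriented hyperbolic $3$-manifold and an acyclic character $\rho$ of its fundamental group such that $R_\rho$ has a double zero at $\sigma=0$. One can choose $\rho$ arbitrarily close to the trivial character, and joined to a unitary character by a path of acyclic characters.
\end{thm}

Becker and Lawton \cite{BL} recently disproved the uncorrected Fried conjecture for unitary characters, also close to the trivial one, by perturbing a hyperbolic metric. In Theorem \ref{T2} the metric is hyperbolic and the character is not unitary.

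\subsection{The conjecture of Bismut and Shen}
Correcting the zeta function by the torsion of the resonant states is an idea of Chaubet and Dang \cite{CD}, for contact Anosov flows. They proved that the quotient of their invariant by the Turaev torsion is locally constant on acyclic representations. Bismut and Shen \cite{BS} attached to any Anosov vector field $\cX$ on a closed manifold $Y$, and any flat bundle $F$, a \emph{Fried section} $\tau(i_\cX)\in\det H^\bullet(Y,F)$. They showed that it is invariant under Anosov deformations, and conjectured that its Ray--Singer norm is $1$ for unimodular $F$. When $\dim Y$ is odd, this norm is canonical for every $F$ \cite{BZ}. See \cite{DGRS,HT} for results in small dimensions.

\begin{thm}\label{T3}
Let $Z$ be a closed oriented hyperbolic manifold of odd dimension $m\ge3$, with unit tangent bundle $Y$. Let $F$ be any flat bundle on $Y$; it is pulled back from $Z$. Let $\cX$ be joined to the geodesic vector field by a smooth path of Anosov vector fields. Under the Leray isomorphism $\det H^\bullet(Y,F)\simeq(\det H^\bullet(Z,F))^2$, we have
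\[
\tau(i_\cX)=\pm\,\CM(F)^{-1}.
\]
Moreover, the Ray--Singer norm of $\tau(i_\cX)$ is $1$.
\end{thm}

This covers the geodesic flow of every metric joined to the hyperbolic one through negatively curved metrics, including the metrics of \cite{BL}.

We do not determine the signs in Theorems \ref{T1} and \ref{T3}, and we do not treat even dimensions. In higher rank, the geodesic flow is not Anosov, and our definition of resonant states is algebraic.

\subsection{The proof of Theorem \ref{T1}}
The representation $\rho$ may be rigid, so we do not try to deform it. The quotient of the two sides of \eqref{main} depends only on a Harish-Chandra module attached to $\rho$. It makes sense for any module with nilpotent Casimir, and it is multiplicative in exact sequences. We may therefore compute it on standard modules. Since $\delta>0$, these can always be deformed, and all our complexes then become acyclic.

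The use of $\fn$-homology to study dynamical zeta functions is classical \cite{J,S18}, and we rely on an index formula from \cite{S18,S20}. The link between resonant states and horocyclic derivatives goes back to \cite{DFG}.

\subsection{Organisation of the article}
Section \ref{S1} contains the linear algebra, and Section \ref{S2} constructs the resonance complex. Section \ref{S3} proves the comparison formula for Harish-Chandra modules. Theorems \ref{T1}, \ref{T3} and \ref{T2} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

\subsection{Notation}
Brackets are supercommutators. We write $\sdim$ and $\sdet$ for the superdimension and the superdeterminant. A subscript $\lambda$ or $\beta$ denotes a generalised eigenspace. Determinant lines are identified up to sign. Let $\mathscr Z$ be the centre of the enveloping algebra $U(\fg_\bC)$, let $\chi_1$ be its character on the trivial module, and let $C^\fg\in\mathscr Z$ be the Casimir element, normalised to act as the Hodge Laplacian on $G/K$.

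\section{The torsion of a complex with an involution}\label{S1}

We first fix our conventions on torsion, and then evaluate it in the two situations needed later.

\subsection{Definitions}
Let $(E,d)$ be a finite dimensional complex over a field of characteristic $0$, and let $\gamma$ be an odd involution of $E$. For $0\ne x\in\det E^{\rm even}$, the element $x\otimes(\gamma x)^{-1}$ of $\det E=\bigotimes(\det E^i)^{(-1)^i}$ does not depend on $x$. We denote its image in $\det H^\bullet(E)$ by $[E]$. We use the following standard facts \cite{Mi}.

If $E$ is acyclic and $h$ is a contracting homotopy, then
\begin{equation}\label{dh}
[E]=\pm\det\big(\gamma(d+h)|_{E^{\rm even}}\big).
\end{equation}
This number is multiplicative in short exact sequences of acyclic complexes with involution. If $f:E\to E'$ is a quasi-isomorphism, and its cone carries the sum of the involutions, then
\begin{equation}\label{cone}
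[E']=\pm[\Cone f]\cdot f_*[E].
\end{equation}
Finally, a finite complex of free $\bC[[t]]$-modules of finite rank which is acyclic modulo $t$ is contractible. In this case \eqref{dh} is a unit of $\bC[[t]]$, whose constant term is the torsion of the reduction.

\subsection{Two evaluations}
\begin{lem}\label{L1}
If $\gamma d\gamma$ has degree $-1$ and $\Box=[d,\gamma d\gamma]$ is invertible, then
$[E]^2=\prod_i\det(\Box|_{E^i})^{(-1)^{i+1}i}$.
\end{lem}
\begin{proof}
Put $d^*=\gamma d\gamma$, and take $h=d^*\Box^{-1}$ in \eqref{dh}. The operator $\gamma(d+h)$ preserves the splitting $E=\ker d^*\oplus\ker d$. Its square is $\Box$ on the first summand and $\Box^{-1}$ on the second. As $d$ maps the first isomorphically onto the second, $[E]^2=\sdet(\Box|_{\ker d^*})$, which is the stated product.
\end{proof}

\begin{lem}\label{L2}
Let the field be algebraically closed. Let $\iota,\alpha$ have degrees $-1,1$, with $\iota^2=\alpha^2=0$ and $[\iota,\alpha]=1$, and assume that $L=[d,\iota]$ commutes with $\alpha$. Put $\gamma=\iota+\alpha$ and $\cK=\ker\iota$. Suppose that there is $h$ of degree $-1$ such that $[\iota,h]=[L,h]=0$ and $[d,h]$ is invertible. Then $E$ is acyclic,
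\[
\sdim\cK_0=0,\qquad [E]=\pm\prod_{\lambda\ne0}\lambda^{\sdim\cK_\lambda},
\]
where the eigenspaces are those of $L$.
\end{lem}
\begin{proof}
The homotopy $h$ shows that $E$ is acyclic. We may assume that $L$ has only one eigenvalue. We have $E=\cK\oplus\alpha\cK$, and $dk\equiv\alpha Lk$ modulo $\cK$ for $k\in\cK$. If $L$ is invertible, comparing the bases $(k_i,\alpha k_i)$ and $(k_i,dk_i)$ gives $[E]=\pm\sdet(L|_\cK)$.

If $L$ is nilpotent, the subspaces $L^pE$ are stable under all our operators, so we may assume that $L=0$. Then $\cK$ is a subcomplex stable under $h$, and is therefore acyclic. In particular, $\sdim\cK=0$. The map $\iota$ identifies $E/\cK$ with $\cK$ shifted by one degree. The torsions of $\cK$ and $E/\cK$ cancel, and $[E]=\pm1$.
\end{proof}

\section{The resonance complex of a Harish-Chandra module}\label{S2}

In this section, we attach to a Harish-Chandra module and to a suitable geodesic direction a finite dimensional complex, and we compute its cohomology. The group $\Gamma$ is used only for motivation.

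\subsection{Fundamental directions}
Let $T\subset K$ be a maximal torus, with Weyl group $W=N_K(T)/T$. The space $\fb=\fp^T$ is abelian of dimension $\delta$, and $W$ acts on it. Fix a unit vector $b\in\fb$, with stabiliser $K_b\subset K$. Write the centraliser of $b$ in $\fg$ as the orthogonal sum $\bR b\oplus\fm$, with $\fm=\fp_b\oplus\fk_b$. Let $\fn$ and $\bar\fn$ be the sums of the positive and of the negative eigenspaces of $\ad b$.

The space $\Gamma\backslash G/K_b$ is an invariant subset of the unit tangent bundle of $Z$, on which $b$ generates the geodesic flow. Counting the fixed points of $T$ gives
\[
e_b:=\chi(K/K_b)=|Wb|.
\]

\begin{lem}\label{L3}
Let $X$ be an admissible $K_b$-module. If $\delta\ge3$, then $\sdim(\Lambda^\bullet\fp_b^*\otimes X)^{K_b}=0$. If $\delta=1$, then
\[
\sdim(\Lambda^\bullet\fp_b^*\otimes X)^{K_b}=[K_b:K_b^0]^{-1}\sdim(\Lambda^\bullet\fp_b^*\otimes X)^{K_b^0}.
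\]
\end{lem}
\begin{proof}
By orthogonality of characters, it suffices to show that if $k\in K_b$ has no nonzero fixed vector in $\fp_b$, then $\delta=1$ and $k\in K_b^0$. For such $k$, the line $\bR b$ is maximal abelian in $\fp^k$. Let $T'$ be a maximal torus of $K$ containing $k$. Then $\fp^{T'}\subset\fp^k$ is abelian of dimension $\delta$. The maximal abelian subspaces of $\fp^k$ are conjugate under the centraliser of $k$ in $K$. Hence $\delta=1$, and we can choose $T'$ so that $\fp^{T'}=\bR b$. Then $k\in T'\subset K_b^0$.
\end{proof}

\subsection{The Jacquet module}
Let $V$ be a Harish-Chandra $(\fg_\bC,K)$-module. By \cite[Proposition 2.24]{HS}, the spaces $H_k(\fn,V)$ are Harish-Chandra modules for the centraliser of $b$. In particular, they are $K_b$-admissible and are killed by a polynomial in $b$.

Each $\fn^NV/\fn^{N+1}V$ is a quotient of $\fn^{\otimes N}\otimes H_0(\fn,V)$. So for $\beta\in\bC$, the generalised eigenspace $J_\beta(V)=(V/\fn^NV)_\beta$ of $b$ is admissible, and is independent of $N\gg1$. The algebra $\fg$ acts on
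\[
J(V)=\bigoplus_\beta J_\beta(V),\qquad \widehat V=\varprojlim V/\fn^NV=\prod_\beta J_\beta(V).
\]
The next result is classical \cite[Section 2]{HS}; we recall the argument.

\begin{prop}\label{Jac}
The functors $J_\beta$ are exact. The maps $V\to\widehat V\leftarrow J(V)$ induce isomorphisms in $\fn$-homology.
\end{prop}
\begin{proof}
Let $\fn_0$ be the nilradical of a minimal parabolic subalgebra contained in $\bR b\oplus\fm\oplus\fn$, and put $U_0=U(\fn_{0,\bC})$. The module $V$ is finitely generated over $U_0$ \cite[3.7.2]{W}, and the ideal $\fn U_0$ has the Artin--Rees property \cite{Mc}. So $P\mapsto(P/\fn^NP)_N$ is an exact functor from finitely generated $U_0$-modules to pro-vector spaces. This gives the first assertion.

The map $H_k(\fn,P)\to(H_k(\fn,P/\fn^NP))_N$ is a pro-isomorphism for free $P$, as one sees from the grading of $U(\fn)$ by $\ad b$. By a finite projective resolution, the same holds for $P=V$. Taking generalised eigenspaces of $b$ gives the second assertion.
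\end{proof}

\subsection{The complexes}
Consider the relative Lie algebra complexes
\[
\cC(V)=(\Lambda^\bullet\fp^*\otimes V)^K,\qquad \cC_b(X)=(\Lambda^\bullet(\fg/\fk_b)^*\otimes X)^{K_b},
\]
where $X$ is any module with compatible actions of $\fg$ and $K_b$. We equip $\cC(V)$ with the involution $\gamma=\sqrt{-1}^{(m+1)/2}(-1)^{k(k+1)/2}*$ in degree $k$. Then $\gamma d\gamma$ is the codifferential, and Kuga's formula \cite[Chapter II]{BW} reads $[d,\gamma d\gamma]=C^\fg$.

On $\cC_b(X)$, let $\iota$ be the contraction by $b$ and put $\alpha=B(b,\cdot)\wedge$. The operator $L=[d,\iota]$ is the diagonal action of $b$, and commutes with $\alpha$.

\begin{defin}
The \emph{resonance complex} $\cR_b(V)$ is the generalised kernel of $L$ in $\cC_b(J(V))$, with the involution $\iota+\alpha$.
\end{defin}

This complex is finite dimensional, and is an exact functor of $V$. It is a direct factor of $\cC_b(\widehat V)$, so there is a natural surjection $p:\cC_b(V)\to\cR_b(V)$.

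Since $T\subset K_b$, Borel's theorem says that $H^\bullet(K/K_b)$ is even, of dimension $e_b$, and spanned by Chern--Weil classes of $K\to K/K_b$. Using the invariant connection on $G\to G/K_b$, we obtain a graded space $\Psi\subset\cC_b(\bC)$ of closed forms which restricts isomorphically onto $H^\bullet(K/K_b)$.

\begin{prop}\label{qi}
The map $\Phi_b:\cC(V)\otimes\Psi\to\cR_b(V)$ given by $\omega\otimes\psi\mapsto p(\omega\wedge\psi)$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
Filter $\cC_b(V)$ by the degree in $\fp^*$. The first page of the spectral sequence is
\[
H^\bullet(\fk,K_b;\Lambda^\bullet\fp^*\otimes V)=\cC(V)\otimes H^\bullet(K/K_b),
\]
because nontrivial $K$-types have no cohomology. So the wedge product is a quasi-isomorphism from $\cC(V)\otimes\Psi$ to $\cC_b(V)$.

Next, use the Hochschild--Serre filtration of $\cC_b(V)$ for the subalgebra $\fk_b\oplus\fn$. Its first page is $H^\bullet(\fn,A\otimes V)^{K_b}$, where $A=\Lambda^\bullet(\fg/(\fk_b+\fn))^*$ is an iterated extension of trivial $\fn$-modules. By Proposition \ref{Jac} and Poincar\'e duality for $\fn$, the map $\cC_b(V)\to\cC_b(\widehat V)$ is a quasi-isomorphism. Finally, $\iota L^{-1}$ contracts the complement of $\cR_b(V)$ in $\cC_b(\widehat V)$.
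\end{proof}

As $\sdim\cC(V)=0$, the map $\Phi_b$ allows us to regard $[\cR_b(V)]$ as an element of $(\det H^\bullet(\cC(V)))^{e_b}$, without choosing a basis of $\Psi$.

\begin{lem}\label{L4}
If $z\in\mathscr Z$ and $\chi_1(z)=0$, there is an operator $h_z$ of degree $-1$ on $\cC_b(X)$, natural in $X$, such that $[d,h_z]=z$ and $[\iota,h_z]=[L,h_z]=0$.
\end{lem}
\begin{proof}
Let $(x_i)$ be a basis of $\fg$, with dual basis $(x^i)$. By complete reducibility, $z=\sum x_iu_i$ for an invariant tensor $\sum x_i\otimes u_i\in\fg\otimes U(\fg_\bC)$. Put $h_z=\sum i_{x_i}u_i$ on $\Lambda^\bullet\fg^*\otimes X$. This operator is invariant and anticommutes with all contractions, so it acts on $\cC_b(X)$. Cartan's formula gives
\[
[d,h_z]=z+\sum_i\ad^*(x_i)u_i-\sum_{i,j}i_{x_i}x^j\wedge[x_j,u_i].
\]
By invariance, the last term, with its sign, equals $\sum i_{[x_j,x_i]}x^j\wedge u_i$. Since $\fg$ is unimodular, this is $-\sum\ad^*(x_i)u_i$.
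\end{proof}

\subsection{The total torsion}
Choose a $W$-invariant convex polytope in $\fb$ with $0$ in its interior, and one face $s$ in each $W$-orbit of boundary faces. Let $b_s$ be the unit vector pointing to the barycentre of $s$, and put $\epsilon_s=(-1)^{\dim s}$. The boundary is an even dimensional sphere, so
\begin{equation}\label{two}
\sum_s\epsilon_se_{b_s}=2.
\end{equation}
We set
\[
\tau(V)=\prod_s[\cR_{b_s}(V)]^{\epsilon_s}\in\big(\det H^\bullet(\cC(V))\big)^2.
\]
When $\delta=1$, the $b_s$ are just representatives of the two unit vectors of $\fb$ modulo $W$.

\section{A comparison formula}\label{S3}

We now compare $\tau(V)$ with $[\cC(V)]^2$. Section \ref{S31} states the formula, Section \ref{S32} locates the eigenvalues of $L$ that contribute, and Section \ref{S33} carries out the deformation.

\subsection{The statement}\label{S31}
Assume first that $\delta=1$. We recall the following facts from \cite[Sections 3 and 5]{S20}, where $K_b^0$ is called $K_M$.

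The algebra $\fn$ is abelian of even dimension $2\ell$, and $b$ acts on it by a scalar $a>0$. (If $b$ is central, $\ell=0$ and $a$ plays no role.) The algebra $\fm$ acts on $\fn$ with trace zero. The $\fm$-modules $\eta_j=\Lambda^j\fn_\bC^*$ satisfy $\eta_j\simeq\eta_{2\ell-j}$, and are unchanged if $b$ is replaced by $-b$. There is a unique virtual representation $\widehat\eta_j$ of $K$ which restricts to $\Lambda^\bullet\fp_b^*\otimes\eta_j$ on $K_b^0$. Set
\begin{equation}\label{cV}
r_j(V)=\sdim(V\otimes\widehat\eta_j)^K,\qquad c(V)=\prod_{j<\ell}\big(2(\ell-j)a\big)^{2(-1)^{j-1}r_j(V)}.
\end{equation}
We also need the index formula
\begin{equation}\label{index}
\chi(K/K_b^0)\,r_j(V)=\sdim\big(\Lambda^\bullet\fp_b^*\otimes H_\bullet(\fn,V)\otimes\eta_j\big)^{K_b^0}.
\end{equation}
This is \cite[Theorem 8.14]{S18}, extended to all Harish-Chandra modules in the proof of \cite[Proposition 6.9]{S20}. It is immediate if $b$ is central. By Lemma \ref{L3}, it remains true with $K_b$ in place of $K_b^0$ on both sides.

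If $\delta\ge3$, we set $c(V)=1$.

\begin{thm}\label{comp}
If $C^\fg$ acts nilpotently on the Harish-Chandra module $V$, then
\[
\tau(V)=\pm\,c(V)\,[\cC(V)]^2.
\]
\end{thm}

\subsection{A quadratic equation}\label{S32}
Assume that $\delta=1$. Let $X$ be a $(\fg,K_b)$-module over an extension of $\bC$, which is a direct sum of admissible generalised eigenspaces of $b$. Put
\[
n_j(X,\lambda)=\sdim\big(\Lambda^\bullet\fp_b^*\otimes\Lambda^\bullet\fn\otimes X\otimes\eta_j\big)^{K_b}_\lambda.
\]
The grading comes from the first two factors, and $\lambda$ is an eigenvalue of the diagonal action $L$ of $b$. Since $B$ identifies $\bar\fn^*$ with $\fn$, the kernel $\cK$ of $\iota$ in $\cC_b(X)$ satisfies
\begin{equation}\label{Kn}
\sdim\cK_\lambda=\sum_{j=0}^{2\ell}(-1)^jn_j(X,\lambda).
\end{equation}

\begin{lem}\label{L5}
If $C^\fg$ acts on $X$ by a scalar $q$, then $n_j(X,\lambda)=0$ unless
\begin{equation}\label{quad}
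\lambda^2-2(\ell-j)a\lambda+q=0.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{L3}, we may replace $K_b$ by $K_b^0$. Applying the Euler--Poincar\'e principle twice, we are reduced to the generalised $\lambda$-eigenspaces in
\begin{equation}\label{HH}
H^i\big(\fm,K_b^0;H_k(\fn,X)\otimes\eta_j\big).
\end{equation}
By the Casselman--Osborne lemma \cite{CO}, $C^\fg$ acts on $H_k(\fn,X)$ through its Harish-Chandra projection, which is $C^\fm-b^2+2\ell ab$.

For the trivial module, this shows that $C^\fm$ acts on $\Lambda^j\fn$ by $j(j-2\ell)a^2$. By Wigner's lemma \cite[Chapter I]{BW}, the action of $C^\fm$ on $H_k(\fn,X)$ induces the same scalar on \eqref{HH}. The action of $b$ on $H_k(\fn,X)$ induces $L+ja$. Thus, on \eqref{HH},
\[
q=j(j-2\ell)a^2-(L+ja)^2+2\ell a(L+ja)=-L^2+2(\ell-j)aL.\qedhere
\]
\end{proof}

Suppose that $C^\fg=0$ on $V$, and write $n_j=n_j(J(V),0)$. We claim that
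\begin{equation}\label{nr}
n_j+n_{2\ell-j}=e_br_j(V)\quad(j<\ell),\qquad n_\ell=e_br_\ell(V).
\end{equation}
Indeed, let $\mu_j(\beta)=\sdim(\Lambda^\bullet\fp_b^*\otimes H_\bullet(\fn,V)_\beta\otimes\eta_j)^{K_b}$. Proposition \ref{Jac} gives $n_j(J(V),\lambda)=\mu_j(\lambda+ja)$. By Lemma \ref{L5}, $\mu_j$ is supported on $\{ja,(2\ell-j)a\}$. By Lemma \ref{L3}, $\mu_j=\mu_{2\ell-j}$. By \eqref{index}, $\sum_\beta\mu_j(\beta)=e_br_j(V)$. These facts give \eqref{nr}.

\subsection{Proof of Theorem \ref{comp}}\label{S33}
\emph{Step 1: reduction to standard modules.} By \eqref{cone} and \eqref{two},
\[
\kappa(V):=\tau(V)/[\cC(V)]^2=\pm\prod_s[\Cone\Phi_{b_s}]^{\epsilon_s}.
\]
Each cone is an exact functor of $V$, with values in acyclic complexes with involution. So $\kappa$, like $c$, is a homomorphism from the Grothendieck group to $\bC^*/\{\pm1\}$.

In this group, every irreducible module is an integral combination of standard modules with the same infinitesimal character \cite[Proposition 6.6.7]{V}. These have the form ${\rm Ind}_{M'A'N'}^G(\xi\otimes e^\nu)$, where $\xi$ is a discrete series or a limit of discrete series of $M'$. Since $\delta>0$, the group $G$ has no compact Cartan subgroup, so $A'\ne\{1\}$. We may therefore assume that $V$ is such a module, with $C^\fg=0$.

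\emph{Step 2: a formal deformation.} Replace $\nu$ by $\nu+t\nu'$, with $\nu'$ real and nonzero. In the compact picture, this defines a $\bC[t]$-linear $(\fg,K)$-module structure on $V\otimes\bC[t]$. The Casimir acts by a quadratic polynomial $q(t)$ with $q(0)=0$. The quotients $V_N=V\otimes\bC[t]/(t^N)$ are Harish-Chandra modules.

Let $O=\bC[[t]]$, and let $\Bbbk$ be an algebraic closure of $\bC((t))$. Let $\cE$ be an exact linear functor from Harish-Chandra modules to finite dimensional vector spaces. Multiplication by $t^{N-1}$ induces an isomorphism $V_N/tV_N\to t^{N-1}V_N$, and $\cE$ preserves this property. So $\cE(V_N)$ is free over $O/(t^N)$. Hence $\cE^O=\varprojlim\cE(V_N)$ is a free $O$-module of finite rank with reduction $\cE(V)$. Put $\cE^\Bbbk=\cE^O\otimes_O\Bbbk$.

We apply this construction to $\cC$, to $\cR_b$, to the cones, and to the $K_b$-isotypic components of the $J_\beta$. The sum of the latter is a $(\fg,K_b)$-module $J^\Bbbk$ on which $C^\fg=q$. The complex $\cR_b^\Bbbk$ is the part of $\cC_b(J^\Bbbk)$ where the eigenvalues of $L$ are \emph{small}, that is, have positive valuation or vanish.

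As $q\ne0$, Lemmas \ref{L1}, \ref{L2} and \ref{L4} show that $\cC^\Bbbk$ and $\cR_b^\Bbbk$ are acyclic, and that
\begin{equation}\label{eval}
[\cC^\Bbbk]^2=q^{-\chi'},\qquad [\cR_b^\Bbbk]=\pm\prod_{\lambda\ne0\text{ small}}\lambda^{\sdim\cK_\lambda}.
\end{equation}
Here $\chi'=\sum(-1)^ii\dim\cC^i(V)$, and $\cK$ is the kernel of $\iota$ in $\cC_b(J^\Bbbk)$. The cones over $O$ are acyclic modulo $t$. Thus $\kappa(V)$ is, up to sign, the constant term of the unit
\begin{equation}\label{unit}
q^{\chi'}\prod_s[\cR_{b_s}^\Bbbk]^{\epsilon_s}\in O^*.
\end{equation}

\emph{Step 3: the case $\delta\ge3$.} The character of $\sum(-1)^ii\Lambda^i\fp$ at $k\in K$ is the derivative of $\det(1-x\Ad k|_\fp)$ at $x=1$. It vanishes because $\dim\fp^k\ge\delta\ge2$. Hence $\chi'=0$. Lemma \ref{L3} gives $\sdim\cK_\lambda=0$ for all $\lambda$. So $\kappa(V)=\pm1$.

\emph{Step 4: the case $\delta=1$.} As $T$-modules, $\fp\simeq\bR\oplus\fp_b\oplus\fn$. The same derivative now gives $\sum(-1)^{i-1}i\Lambda^i\fp^*=\sum(-1)^j\widehat\eta_j$. Writing $r_j=r_j(V)$, we get
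\begin{equation}\label{chi}
-\chi'=(-1)^\ell r_\ell+2\sum_{j<\ell}(-1)^jr_j.
\end{equation}
The sum of the $n_j(J^\Bbbk,\lambda)$ over small $\lambda$ is the graded rank of a free $O$-module. It can be computed at $t=0$, and equals $n_j$.

If $j\ne\ell$, equation \eqref{quad} has exactly one small root, namely $q(1+\mathcal O(t))/(2(\ell-j)a)$. If $j=\ell$, its roots are $\pm\sqrt{-q}$. By Lemma \ref{L5}, \eqref{Kn}, \eqref{nr} and \eqref{eval},
\[
[\cR_b^\Bbbk]=\pm(1+\mathcal O(t))\,\big(\sqrt{-q}\big)^{(-1)^\ell e_br_\ell}\prod_{j<\ell}\Big(\frac q{2(\ell-j)a}\Big)^{(-1)^je_br_j}.
\]
By \eqref{two}, taking the product over $s$ replaces $e_b$ by $2$. By \eqref{chi}, the powers of $q$ in \eqref{unit} then cancel, and its constant term is $\pm c(V)$. This proves Theorem \ref{comp}.\qed

\section{The formula for an arbitrary twist}\label{S4}

Here we apply Theorem \ref{comp} to the right regular representation on $\mathcal S=C^\infty(\Gamma\backslash G,F)$.

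\subsection{The two torsions}
We use the following results of \cite[Sections 6.2 and 7]{S20}. For a character $\chi$ of $\mathscr Z$, the $K$-finite vectors of $\mathcal S$ with generalised infinitesimal character $\chi$ form a Harish-Chandra module $V_\chi$. The sum of the $V_\chi$ is dense in $L^2$. A given $K$-type occurs in only finitely many $V_\chi$ with $\chi(C^\fg)=0$, and
\[
\Omega_0^\bullet=\bigoplus_{\chi(C^\fg)=0}\cC(V_\chi).
\]
The complex $\Omega_0^\bullet$ computes $H^\bullet(Z,F)$, and by Wigner's lemma only $\chi_1$ contributes.

\begin{defin}
The \emph{resonance torsion} is $\Tres(F)=\tau(V_{\chi_1})^{-1}$.
\end{defin}

Cappell and Miller compare the isomorphisms of $\det\Omega_0^\bullet$ with the determinant lines of the cohomology of $d$ and of the homology of $d^*$. The involution $\gamma$ exchanges these two complexes and reverses parity. Their torsion is therefore
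\begin{equation}\label{CM}
\CM(F)=\pm\,D_\rho\,[\Omega_0^\bullet]^{-2}.
\end{equation}

\subsection{Proof of Theorem \ref{T1}}
Let $V$ be the sum of $V_{\chi_1}$ and of the finitely many other $V_\chi$ with $\chi(C^\fg)=0$ which contribute to $\Omega_0^\bullet$ or, when $\delta=1$, to some $r_j$. Then $\cC(V)=\Omega_0^\bullet$.

If $\delta\ge3$, then $R_\rho=1$ and $D_\rho=C_\rho=1$ by \cite{S20}. If $\delta=1$, then by \cite[Section 5.4]{S20}, the constant in \eqref{Shen} and the order $r_\rho$ of $R_\rho$ at $0$ are
\begin{equation}\label{Cr}
C_\rho=\prod_{j<\ell}\big(-4(\ell-j)^2a^2\big)^{(-1)^{j-1}r_j(V)},\qquad r_\rho=2\sum_{j\le\ell}(-1)^{j-1}r_j(V).
\end{equation}
In both cases, $C_\rho=\pm c(V)$.

For $\chi\ne\chi_1$, choose $z\in\mathscr Z$ with $\chi_1(z)=0\ne\chi(z)$. Lemmas \ref{L2} and \ref{L4} give $[\cR_b(V_\chi)]=\pm1$. So $\Tres(F)=\pm\tau(V)^{-1}$. By \eqref{Shen}, Theorem \ref{comp} and \eqref{CM},
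\[
R_\rho^*\,\Tres(F)=\pm\,C_\rho D_\rho\,c(V)^{-1}[\Omega_0^\bullet]^{-2}=\pm\,\CM(F).
\]
This proves Theorem \ref{T1}. It also shows that $\Tres(F)$ does not depend on the choices made in Section \ref{S2}.\qed

\section{The Fried section of a hyperbolic manifold}\label{S5}

In this section, $G={\rm SO}^0(m,1)$ with $m\ge3$, and $\Gamma$ is torsion free. We identify $\Tres(F)$ in terms of Pollicott--Ruelle resonant states, and then compute norms.

\subsection{Resonant states}
Here $\delta=1$, and $W$ exchanges $b$ and $-b$. We have $Y=\Gamma\backslash G/K_b$ and $\Omega^\bullet(Y,F)=\cC_b(\mathcal S)$. The geodesic vector field $\cX_0$ is induced by $b$, and $\fn$ gives the stable direction. The fibre $\mathbb S^{m-1}$ of $Y\to Z$ is simply connected, so every flat bundle on $Y$ comes from $Z$.

We use the following standard facts \cite{DZ,DR,CD,BS}.
\begin{enumerate}[a)]
\item The resolvent $\int_0^\infty e^{-t(L+\sigma)}dt$ extends meromorphically in $\sigma$, as an operator from forms to currents. Its residue $\Pi$ at $0$ has a finite dimensional image $\cD$, on which $L$ is nilpotent. The map $\Pi:\Omega^\bullet(Y,F)\to\cD$ is a quasi-isomorphism. It commutes with every differential operator which commutes with $L$.
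\item A continuous linear form on $\Omega^\bullet(Y,F)$ factors through $\Pi$ if it vanishes on the image of a power of $L$, and if its wave front set annihilates the flow and stable directions.
\end{enumerate}

Equip $\cD$ with the involution $\iota+\alpha$. The zeta function whose order at $-\lambda$ is $\sdim(\ker\iota)_\lambda$ is $R_\rho^{-1}$. Taking the spectral cut in \cite{BS} so small that it contains no nonzero resonance, the definition of the Fried section becomes
\begin{equation}\label{Fried}
\tau(i_{\cX_0})=\pm\,(R_\rho^*)^{-1}[\cD].
\end{equation}

\begin{prop}\label{PR}
Under the Leray isomorphism, $[\cD]=\pm\,\Tres(F)^{-1}$.
\end{prop}
\begin{proof}
The algebra $\mathscr Z$ and the operators $h_z$ act by differential operators which commute with $L$. So $\cD=\bigoplus_\chi\cD_\chi$, and Lemmas \ref{L2} and \ref{L4} show that $\cD_\chi$ is acyclic with torsion $\pm1$ for $\chi\ne\chi_1$.

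Put $V=V_{\chi_1}$. It remains to prove that $\Pi:\cC_b(V)\to\cD_{\chi_1}$ is onto and has the same kernel as $p$. Indeed, it then induces an isomorphism $\cR_b(V)\simeq\cD_{\chi_1}$ compatible with $d$, $\iota$ and $\alpha$, and $\Phi_b$ becomes the Leray--Hirsch map.

\emph{Surjectivity.} On each $K$-type, the generalised eigenvectors of the elliptic operator $C^\fg$ span a dense subspace of $L^2$. Applying powers of its resolvent gives density in every Sobolev space. So $\bigoplus V_\chi$ is dense in $\mathcal S$. As $\cD$ is finite dimensional, $\Pi$ maps $\bigoplus\cC_b(V_\chi)$ onto $\cD$, and it respects the decomposition in $\chi$.

\emph{The inclusion $\ker p\subset\ker\Pi$.} For $x_1,\dots,x_N\in\fn$ and $v\in\mathcal S$, we have
\[
e^{-tb}x_1\cdots x_Nv=e^{-tNa}x_1\cdots x_Ne^{-tb}v.
\]
The sup norm of $e^{-tb}v$ grows at most exponentially, at a rate independent of $v$. So if $u\in\cC_b(V)$ has coefficients in $\fn^NV$, then $e^{-tL}u=\mathcal O(e^{(C-Na)t})$ as a current, with $C$ independent of $N$. For large $N$, the resolvent applied to $u$ is holomorphic at $0$, and $\Pi u=0$.

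Thus $\Pi$ factors through the finite dimensional space $(\Lambda^\bullet(\fg/\fk_b)^*\otimes V/\fn^NV)^{K_b}$. It kills the generalised eigenspaces of $L$ for nonzero eigenvalues, so it factors through $p$.

\emph{The inclusion $\ker\Pi\subset\ker p$.} Let $V'$ be the analogue of $V$ for $F^*$. By duality of spectral projectors, the integral pairing between $V$ and $V'$ is perfect on each $K$-type. The vectors of $V'$ are analytic, so their annihilator $V'^\perp$ in $L^2(\Gamma\backslash G,F)$ is $G$-invariant. Hence $\mathcal H=L^2(\Gamma\backslash G,F)/V'^\perp$ is a Hilbert representation whose space of $K$-finite vectors is $V$. The projection gives a continuous equivariant map from $\mathcal S$ to the space $\mathcal H^\infty$ of smooth vectors, which is the identity on $V$.

Now $\fn$ is the nilradical of a minimal parabolic subalgebra. By the Casselman--Wallach theorem and Casselman's automatic continuity theorem \cite[Theorem 11.4]{BeK}, every linear form on $V/\fn^NV$ extends continuously to $\mathcal H^\infty$.

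Let $f$ be a linear form on $\cR_b(V)$. By the above, $f\circ p$ extends to a continuous linear form $w$ on $\cC_b(\mathcal S)$. Since $V$ is dense in $\mathcal H^\infty$, the lift of $w$ to $\Gamma\backslash G$ is killed by $\fn^N$ and by $L^N$ for large $N$. Its wave front set therefore annihilates $\fn$ and $b$. By b), $w$ factors through $\Pi$. So if $u\in\cC_b(V)$ and $\Pi u=0$, then $f(pu)=0$ for every $f$, and $pu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
By \cite[Theorem 1.1]{BS}, $\tau(i_\cX)$ is constant along smooth paths of Anosov vector fields. We may thus take $\cX=\cX_0$. Then \eqref{Fried}, Proposition \ref{PR} and Theorem \ref{T1} give $\tau(i_{\cX_0})=\pm\CM(F)^{-1}$.

We turn to norms. By \cite[Sections 1.4--1.6]{BK}, the refined analytic torsion is $e^{\xi-\sqrt{-1}\pi\eta}[\Omega_0^\bullet]$ times a number of modulus one. Here $e^{2\xi}=D_\rho^{-1}$, and $\eta$ is the eta invariant of the odd signature operator. Moreover, its Ray--Singer norm is $e^{\pi\operatorname{Im}\eta}$. By \eqref{CM}, $\CM(F)$ has norm $1$.

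It remains to show that the Ray--Singer norm $\vartheta(F)$ of the Leray isomorphism is $1$. This isomorphism is induced by the exact sequences
\[
0\to H^k(Z,F)\xrightarrow{\pi^*}H^k(Y,F)\xrightarrow{\pi_*}H^{k-m+1}(Z,F)\to0.
\]
Poincar\'e duality transposes $\pi^*$ and $\pi_*$. On the odd dimensional manifolds $Z$ and $Y$, it induces isometries $\det H^\bullet(F)\simeq\det H^\bullet(F^*)$. So $\vartheta(F)=\vartheta(F^*)$.

The bundle $F\oplus F^*$ is unimodular, so its Ray--Singer and Reidemeister metrics agree \cite{M93}. For Reidemeister metrics, the Leray isomorphism is an isometry by the fibration formula \cite{Fre}, since the fibre $\mathbb S^{m-1}$ has two even dimensional cells and hence trivial torsion. Therefore $\vartheta(F)\vartheta(F^*)=1$, and $\vartheta(F)=1$.\qed

\section{An acyclic character whose zeta function vanishes}\label{S6}

We finish with the proof of Theorem \ref{T2}. We first construct a punctured ball of acyclic characters, and then find in it a character whose flat Laplacian has a large generalised kernel.

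\subsection{Acyclic characters}
Every closed oriented $3$-manifold is homology cobordant to a hyperbolic one \cite{My}. So there is a closed oriented hyperbolic $3$-manifold $Z$ with the cohomology ring of the $3$-torus.

For a complex harmonic $1$-form $\omega\in\bC^3$, let $F_\omega$ be the trivial line bundle with connection $d_\omega=d+\omega\wedge$, and let $\Box_\omega$ be its flat Laplacian. For small $\omega$, let $E_\omega^\bullet$ be the spectral subspace of $\Box_\omega$ for the eigenvalues near $0$. It depends holomorphically on $\omega$, and has dimensions $1,3,3,1$. It is stable under $d_\omega$ and $*$, and it computes $H^\bullet(Z,F_\omega)$.

Identify $E_\omega^\bullet$ with $H^\bullet(Z,\bC)$ by harmonic projection. Since this projection kills exact forms, $d_\omega$ becomes $[\omega]\cup\cdot+\mathcal O(|\omega|^2)$. The cup product by a nonzero class is an exact differential on $\Lambda^\bullet\bC^3$. Exactness is an open condition and the unit sphere is compact. So $F_\omega$ is acyclic on a punctured ball $0<|\omega|<\varepsilon$. This punctured ball is connected, and its purely imaginary points give unitary characters.

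\subsection{Proof of Theorem \ref{T2}}
Let $\mu(\omega)$ be the eigenvalue of $\Box_\omega$ on $E_\omega^0$, and let $A_\omega=*d_\omega$ act on $E_\omega^1$. The holomorphic functions $\mu(\omega)$ and $\Tr A_\omega$ vanish at $0\in\bC^3$. Their common zero set has dimension at least one there, so it contains arbitrarily small points $\omega\ne0$. Fix one of them.

Let $f$ span $E_\omega^0$. By acyclicity, $d_\omega f\ne0$. As $\mu(\omega)=0$, the form $*d_\omega f\in E_\omega^2$ is closed. By acyclicity again, it equals $d_\omega v$ for some $v\in E_\omega^1$. Then
\[
A_\omega v=d_\omega f,\qquad A_\omega d_\omega f=0.
\]
So $0$ is an eigenvalue of $A_\omega$ of algebraic multiplicity at least $2$. Since $\dim E_\omega^1=3$ and $\Tr A_\omega=0$, the operator $A_\omega$ is nilpotent.

Let $d_\omega^*=\gamma d_\omega\gamma$ be the flat codifferential. On $E_\omega^1$, we have $\Box_\omega=A_\omega^2+d_\omega d_\omega^*$. The two terms have product zero in either order, and $(d_\omega d_\omega^*)^2=\mu(\omega)d_\omega d_\omega^*=0$. Hence $\Box_\omega$ is nilpotent on $E_\omega^1$. We conclude that $\dim\Omega_0^0=1$ and $\dim\Omega_0^1=3$.

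In dimension $3$, we have $\ell=1$, $\widehat\eta_0=1$ and $\widehat\eta_1=\fp^*-1$. By \eqref{Cr}, the order of $R_\rho$ at $0$ is
\[
r_\rho=2\dim\Omega_0^1-4\dim\Omega_0^0=2,
\]
where $\rho$ is the holonomy of $F_\omega$. This proves Theorem \ref{T2}.\qed

\end{document}
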